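\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\newcommand{\Si}{\Sigma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bR}{\mathbb R}
\newcommand{\tT}{\mathsf T}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

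\begin{document}

\title[Dirichlet data without loss of derivatives]{Dirichlet boundary data in General Relativity:\\ well-posedness without loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vacuum Einstein equations with prescribed metric on a convex timelike boundary are locally well-posed in Sobolev spaces, with no loss of derivatives from the initial data to the solution. Convexity is a hyperbolicity condition on the Brown-York tensor, and can be read off from the data at the corner. The solution keeps its regularity as long as it remains bounded in $C^2$, uniformly nondegenerate and uniformly convex. When the corner has positive mean curvature, the convexity condition is optimal up to borderline cases.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a compact connected $n$-manifold, $n\ge2$, with nonempty boundary $\Si$, and put $M_T=[0,T]\times S$, $\cC_T=[0,T]\times\Si$. The Dirichlet initial boundary value problem (IBVP) asks for a Lorentz metric on $M_T$ which solves
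\[
E(g):=\Ric_g-\lambda g=0,\qquad\lambda\in\bR,
\]
has given Cauchy data $(g_S,K)$ on $S=\{t=0\}$, and induces a given Lorentz metric $g_\cC=\g$ on $\cC$. Let $A$ be the second fundamental form of $\cC$ for the outward unit normal $\nu$, and let $H=\tr A$. We regard the Brown-York tensor
\[
\Pi=H\g-A
\]
as a quadratic form on covectors.

The main theorem of An and Anderson \cite{AA1} concerns smooth solutions for which $\Pi$ is Lorentzian. It states that, locally in time, the map from such solutions modulo diffeomorphisms to their data is an open embedding of Fr\'echet manifolds. Their estimates lose derivatives, as does the version with finite differentiability which they outline. The theorem therefore does not provide a space of finite regularity preserved by the evolution, or say how a solution can break down. It also leaves the image of the embedding undetermined. We address these three questions here, under the following hypothesis.

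\smallskip
{\sf Convexity Assumption} (C). On $\cC$ one has $\Pi(dt,dt)<0$, and $\Pi(\xi,\xi)>0$ for all $\xi\ne0$ with $\xi(\p_t)=0$.
\smallskip

We call $g$ \emph{admissible} if the slices $S_t$ are spacelike, $\p_t$ is timelike, and (C) holds. The \emph{admissibility constants} are the margins in these strict inequalities, together with $C^0$ bounds for $g$ and $A$. The field $\p_t$ is at our disposal. Invariantly, (C) says that $\Pi^{-1}$ is a Lorentz metric of signature $(-+\cdots+)$ for which the $\Si_t$ are spacelike, and whose timelike cone meets that of $\g$. This is the form in which the assumption $(*)$ of \cite{AA1} enters an energy identity; its wording there is wider, cf.~Theorem \ref{ill}. For example, (C) holds on $\bR\times S\subset\bR^{1,n}$ if $n\ge3$ and $\Si\subset\bR^n$ has positive principal curvatures.

For tensors on $M$ or $\cC$ let
\[
|u(t)|_m=\sum_{j\le m}\|\p_t^ju(t)\|_{H^{m-j}},\qquad \cN^m=\bigcap_{j\le m}C^j([0,T],H^{m-j}).
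\]
The space $\cX^s$ consists of the metrics with $g\in\cN^{s+1}(M)$, $\Rm_g\in\cN^s(M)$ and $A\in\cN^s(\cC)$, with the topology of these three spaces. Thus $\cN^{s+2}\subset\cX^s\subset\cN^{s+1}$. We write
\[
\cE_s(t)=|g(t)|_{s+1}+|\Rm_g(t)|_s+|A(t)|_s .
\]
We use a generalized harmonic gauge $V(g)=\vt$, where $V(g)$ is defined in \eqref{V} and $\vt$ is a given $1$-form.

\emph{Compatible data of order $s$} consist of $\g\in H^{s+3}(\cC_1)$, $\vt\in H^{s+1}(M_1)$, and the jet at $t=0$ of a metric $g_0\in\cX^s$ (defined on at least one side of $S$), such that
\begin{equation}\label{compat}
E(g_0),\quad V(g_0)-\vt,\quad (g_0)_\cC-\g,\quad \p_t\big((g_0)_\cC-\g\big),\quad \Rm_{(g_0)_\cC}-\Rm_\g
\end{equation}
vanish at $t=0$ together with their $t$-derivatives of order at most $s-1$. (The last of these traces exists by the Gauss equation.) These conditions express the constraint equations and the compatibility at the corner. The data are measured by $\cE_s(0)$ and the norms of $\g$ and $\vt$, and are topologized accordingly. In particular, suppose $(g_S,K)\in H^{s+2}\times H^{s+1}$ and $\g\in H^{s+3}$ are compatible in the usual sense, that they extend to a formal solution $g_0\in\cN^{s+2}$. They then give data of order $s$, with $\vt=V(g_0)$.

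\begin{theorem}\label{main}
Let $s_0=\lceil n/2\rceil+2$ and let $s\ge s_0+2$ be an integer. Let $(g_0,\g,\vt)$ be compatible data of order $s$, admissible at $t=0$.
\begin{enumerate}
\item For some $T>0$ there is a unique admissible $g\in\cX^s(M_T)$ with
\begin{equation}\label{IBVP}
\Ric_g=\lambda g,\qquad V(g)=\vt,\qquad g_\cC=\g,\qquad (g,\p_tg)|_S=(g_0,\p_tg_0)|_S .
\end{equation}
The time $T$ depends only on the admissibility constants and the norm of order $s_0$ of the data. These and the norm of order $s$ bound $\sup_{[0,T]}\cE_s$.
\item The solution depends continuously, in $\cX^s(M_T)$, on the data.
\item If the solution exists on $[0,T')$ with $T'<1$, is bounded there in $C^2$, and is uniformly admissible, then it extends in $\cX^s$ beyond $T'$. In particular the maximal time of existence does not depend on $s$, and smooth data have smooth solutions.
\item If $g'\in\cX^s$ is any admissible solution of $E(g')=0$ inducing the same $(g_S,K,\g)$, then $g'=\varphi^*g$ near $S$, for a $C^3$ diffeomorphism $\varphi$ equal to the identity on $S\cup\cC$.
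\end{enumerate}
\end{theorem}

At each later time the solution is again a compatible datum of the same order $s$. This is what we mean by absence of loss. The prescribed metric $\g$ is taken smoother than the trace of a general $g\in\cX^s$. Some such gap is unavoidable, since the Gauss equation forces $R_\g\in\cN^s$.

By Lemma \ref{corner}, all components of $A$ along $\Si$ are explicit functions of $(g_S,K,\g)$. Hence smooth data are induced, for a short time, by an admissible solution \emph{if and only if} they are compatible and pass a pointwise test at the corner.

The condition $\Pi(dt,dt)<0$ means $\tr_\Si A>0$. Given this sign, no substantially weaker pointwise condition on $(\g,A)$ can replace (C) in a statement valid for all $\lambda$.

\begin{theorem}\label{ill}
Let $n\ge3$. Let $\g$ be a constant Lorentz metric on $\bR^n$ with $dt$ timelike, and $A$ a constant symmetric form with $\Pi$ nondegenerate and $\Pi(dt,dt)<0$. Suppose that $\Pi$ is not Lorentzian, or that the closed causal cones of $\g$ and $\Pi^{-1}$ meet only at $0$. Then $(\g,A)$ is induced on $\{x=0\}$ by an Einstein metric on $\bR\times[-\ell,0]_x\times\mathbb T^{n-1}$ at which the linearized Dirichlet problem is ill-posed. Namely, there are $T>0$ and a sequence of smooth variations $h$ for which $E'(h)$, the Dirichlet data and the Cauchy data tend to $0$ in $C^\infty$ on $0\le t\le T$, while $\|A'_h\|_{L^2(\Si_t)}\to\infty$ for each $t\in(0,T]$.
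\end{theorem}

The same failure can occur when $-\Pi$ satisfies (C), even with $\lambda=0$, cf.~Remark \ref{sign}. We prove no positive result for that sign. Nor do we reach the range $s>n/2+1$ which the $C^2$ criterion suggests, or discuss the Fr\'echet manifold structure of \cite{AA1}.

\medskip

The first well-posed vacuum IBVP on a finite boundary is that of Friedrich and Nagy \cite{FN}, based on the Bianchi equations. Kreiss, Reula, Sarbach and Winicour \cite{KRSW} treated harmonic gauge by a hierarchy of Sommerfeld conditions, a device we use in \S3. In both works the boundary data depend on the gauge. Fournodavlos and Smulevici \cite{FS} treated the geometric condition $A=0$, and An and Anderson \cite{AA2} a twisted Dirichlet condition in $C^\infty$. For Dirichlet data on a round cylinder, the recent mode analysis of Seifert, Abalos and Lehner \cite{SAL} gives linear boundary estimates with loss, away from glancing frequencies, and leaves interior estimates aside.

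The main new point here is an identity for the flux through $\cC$ of a Bel-Robinson type energy. By the Gauss and Codazzi equations, this flux is the divergence of a current quadratic in the top derivatives of $A$, plus terms with a div-curl structure. Under (C) the current yields a positive boundary energy. There is an analogy with the estimates of Christodoulou and Lindblad \cite{CL} for a liquid with free surface. Nash-Moser iteration is used only to produce some solution for smooth data. For that step we borrow two ideas from \cite{AA1}: the wave equation for the normal displacement of $\cC$, and an auxiliary gauge condition of Sommerfeld type. No theorem of \cite{AA1} is assumed.

\medskip

In \S2 we describe the corner, the gauge, and a first order system for $(\p g,\Rm,A)$. The $L^2$ estimate for this system is proved in \S3 and applied to nonlinear solutions in \S4. The linearized equations are solved in \S5, and Theorem \ref{main} is proved in \S6. Theorem \ref{ill} is proved in \S7. The Appendix contains an approximation lemma.

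\section{Initial Material}

\subsection{Notation and standard estimates}
Fix a Riemannian product metric on $\bR\times S$ which is also a product near $\cC$. Let $\mathring\nabla$ be its connection and $x\le0$ the signed distance to $\cC$. We use a finite atlas of $t$-independent charts, the boundary charts being boxes with coordinates $(t,x,y)$, and a subordinate partition of unity $\{\zeta\}$. \emph{Tangential} derivatives $\p_a$ are $\p_t,\p_y$ in a boundary chart, and all derivatives in an interior chart.

The Gram-Schmidt process applied to $(\p_t,\p_y,\p_x)$ gives a $g$-orthonormal frame $(e_0,e_I,\nu)$, $1\le I\le n-1$. Indices $a,b,c,d$ run over $0,I$, and Greek indices over the whole frame. The $e_a$ are tangent to the level sets of $x$, and on $\cC$ they depend only on $\g$. The connection of $\g$ is $D$, and $\tT$ denotes restriction to $T\cC$. An unmarked norm is an $L^2$ norm.

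On slices of dimension $n'$ we have $\cN^{m_1}\cdot\cN^{m_2}\subset\cN^m$ if $m_1,m_2\ge m\ge0$ and $m_1+m_2>m+n'/2$. We also use Moser's product and composition inequalities, and the solvability of the Dirichlet problem for wave equations, cf.~\cite{Sa,LLT}. For data vanishing in $t\le0$ the solution satisfies
\begin{equation}\label{Dir}
|z(t)|_m^2+\|\p z\|^2_{H^{m-1}(\cC_t)}\le C\big(\|\Box_gz\|^2_{H^{m-1}(M_t)}+\|z\|^2_{H^m(\cC_t)}\big),\qquad m\ge1,
\end{equation}
where $\p z$ includes the normal derivative. For $m>n/2+1$, the usual commutator estimates show that $g\in\cN^{m+1}$ suffices here.

\subsection{Geometry at the corner}
Let $\nu_S$ be the future unit normal of $S$ and $N$ the outward unit normal of $\Si\subset S$. The future unit normal of $\Si\subset\cC$ has the form $\tau=\cosh\theta\,\nu_S+\sinh\theta\,N$. Let $B_\Si$ and $\chi$ be the second fundamental forms of $\Si$ in $S$ and in $\cC$.

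\begin{lemma}\label{corner}
If $E(g)=0$ and $\tr_\Si A>0$ along $\Si$, then $(g_S,K,\g)$ determine $\theta$ and $A$ along $\Si$.
\end{lemma}

\begin{proof}
Since $\nu=\sinh\theta\,\nu_S+\cosh\theta\,N$, on $T\Si$ we have
\[
\chi=\cosh\theta\,K+\sinh\theta\,B_\Si,\qquad A=\sinh\theta\,K+\cosh\theta\,B_\Si,\qquad A(\tau,\cdot)=-d\theta-K(N,\cdot).
\]
Hence $\tr_\Si A=\big((\tr\chi)^2+(\tr B_\Si)^2-(\tr_\Si K)^2\big)^{1/2}$. The boost of angle $\theta$ takes $(\tr_\Si K,\tr B_\Si)$ to the nonzero vector $(\tr\chi,\tr_\Si A)$, which determines $\theta$. Finally the Gauss equation $H^2-|A|^2=R_\g-(n-1)\lambda$ reads
\[
2(\tr_\Si A)A(\tau,\tau)=(\tr_\Si A)^2-|A_{T\Si}|^2+2|A(\tau,\cdot)_{T\Si}|^2-R_\g+(n-1)\lambda.\qedhere
\]
\end{proof}

\subsection{Gauge fixing}
Let $p=\mathring\nabla g$, with the derivative index first, and set
\begin{equation}\label{V}
V(g)_\alpha=p^\beta{}_{\beta\alpha}-\tfrac12p_\alpha{}^\beta{}_\beta .
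\end{equation}
Write $\delta^*$ for the symmetrized covariant derivative. The reduced equation $E(g)-\delta^*(V(g)-\vt)=0$ is a quasilinear wave equation, so it determines the higher $t$-derivatives of $g$ on $S$ from $(g,\p_tg)$. This pair is in turn determined by $(g_S,K,\nu_S,V(g)|_S)$.

Extend $M$, $\mathring\nabla$ and $\vt$ slightly. For a diffeomorphism $\varphi$, the condition $V(\varphi_*g)=\vt$ is the semilinear wave equation
\begin{equation}\label{wm}
\Box_g\varphi^\alpha+\big(\mathring\Gamma^\alpha_{\beta\kappa}+\delta^\alpha_\beta\vt_\kappa\big)(\varphi)\,g(d\varphi^\beta,d\varphi^\kappa)=0 .
\end{equation}

\begin{lemma}\label{gauge}
Let $m\ge s_0+2$, let $g\in\cN^{m+1}$ be admissible, and let $\vt\in H^{m+1}$. Let $\varphi_0\in\cN^{m+1}$ be the identity on $S$, with $dt(\p_t\varphi_0)>0$. Suppose that at $t=0$ it satisfies \eqref{wm} to order $m-2$, and $\varphi_0|_\cC=\mathrm{id}$ to order $m-1$. Then \eqref{wm} has a solution $\varphi\in\cN^m$ with the Cauchy data of $\varphi_0$ and $\varphi|_\cC=\mathrm{id}$. It is a $C^3$ diffeomorphism between neighborhoods of $S$ in $M$.
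\end{lemma}

\begin{proof}
The two errors of $\varphi_0$, extended by zero to $t<0$, lie in $H^{m-1}(M)$ and $H^m(\cC)$. Picard iteration for the correction, using \eqref{Dir}, converges on a short time interval. The last statement follows from the inverse function theorem, since $\varphi$ fixes $S\cup\cC$.
\end{proof}

\subsection{A first order system}
Let $g$ solve \eqref{IBVP} and let $W$ be its Weyl tensor. In each chart we identify tensors with their frame components, and put $u=(p,W)$. By the definition of $p$, the reduced equation and the Bianchi identity, the expressions
\[
e_\alpha p_{\beta\mu\kappa}-e_\beta p_{\alpha\mu\kappa},\qquad e^\alpha p_{\alpha\mu\kappa},\qquad e_{[\alpha}W_{\beta\sigma]\mu\kappa}
\]
are smooth functions of the point and of $(g,u,\vt,\p\vt)$, affine in $\p\vt$. A trace of the last expression is the divergence of $W$. Hence the symbol of this overdetermined system is injective at every non-null covector. In a boundary chart we divide by $\nu(x)$ and write the system as
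\begin{equation}\label{bulk}
\cD u:=\cD^\nu\p_xu+\cD^a(g)\p_au=\cF(g,u,\vt,\p\vt),
\end{equation}
with $\cD^\nu$ a \emph{constant} injective matrix. In an interior chart the first term is absent.

Set $(B\wedge a)_{abcd}=B_{ac}a_{bd}+a_{ac}B_{bd}-B_{ad}a_{bc}-a_{ad}B_{bc}$, $(da)_{abc}=e_aa_{bc}-e_ba_{ac}$ and $(W_\nu)_{abc}=W_{abc\nu}$. On $\cC$, the Gauss and Codazzi equations and the definitions of $A$ and $V$ give
\begin{equation}\label{bdry}
W^\tT+\tfrac12A\wedge A=\Rm_\g-\tfrac{\lambda}{2n}\g\wedge\g,\qquad dA-W_\nu=\Gamma_\g*A,\qquad \cB p=(\mathring\nabla\g,\,2A,\,\vt).
\end{equation}
Here $\Gamma_\g*A$ is bilinear in $A$ and the connection coefficients of $\g$, and $\cB$ is the constant matrix
\[
\cB p=\big(p_{cab},\ p_{\nu ab}-p_{a\nu b}-p_{b\nu a},\ p^\beta{}_{\beta\alpha}-\tfrac12p_\alpha{}^\beta{}_\beta\big).
\]
Equation \eqref{bulk} can be solved for $\p_xu$, and also for $\p_tu$. Likewise \eqref{bdry} can be solved for $\p_tA$. Indeed, the Codazzi equation gives $\p_tA$ up to a multiple of $dt\otimes dt$, and the trace of the Gauss equation gives $2\langle\Pi,\p_tA\rangle=\p_tR_\g$.

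\section{Energy estimates}

Let $g$ be a Lipschitz metric with $S_t$ spacelike and $\p_t$ timelike. Let $B$ be a Lipschitz symmetric form on $\cC$ such that $\Pi=(\tr B)\g-B$ satisfies (C). We consider the linear system
\begin{equation}\label{lin}
\cD u=F\ \text{ in }M,\qquad W^\tT+B\wedge a=r,\quad da-W_\nu=\rho,\quad\cB p=b\ \text{ on }\cC .
\end{equation}
The unknowns are $u=(p,W)$, with the same algebraic symmetries as before, and a symmetric form $a$ on $\cC$.

\begin{theorem}\label{energy}
If $u,a,r\in H^1$ are supported in a chart and satisfy \eqref{lin}, then
\[
\|(u,a)(t)\|+\|p\|_{L^2(\cC_t)}\le C_0e^{C_1t}\Big(\|(u,a,r)(0)\|+\|b\|_{L^2(\cC_t)}+\int_0^t\|(F,\rho,\p r)\|\Big).
\]
Here $C_0$ depends only on the admissibility constants, and $C_1$ also on the Lipschitz norms of $g$ and $B$.
\end{theorem}

\begin{proof}
The fields $p$ and $(W,a)$ decouple. We treat a boundary chart; in an interior chart one omits the boundary terms.

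\emph{1. The field $p$.} Let $q$ be a $1$-form obtained by contracting the last two indices of $p$ with constants. Its curl and divergence are $O(|F|+C_1|q|)$. Use the stress tensor $q\otimes q-\frac12|q|^2g$ with the timelike multipliers $e_0\pm\frac12\nu$. The energy gained through $\cC$ has density
\[
q_\nu q_0\pm\tfrac14\big(q_\nu^2+q_0^2-\textstyle\sum q_I^2\big).
\]
With the lower sign this is at most $-\frac18q_\nu^2+C\sum q_a^2$. With the upper sign it equals $\frac12q(L)^2-\frac14\sum q_\alpha^2$, where $L=e_0+\nu$. So an $L^2(\cC_t)$ bound for either $q^\tT$ or $q(L)$ controls both $\|q(t)\|$ and $\|q\|_{L^2(\cC_t)}$.

The first alternative applies to the forms $p_{\cdot ab}$. Put $q^{(a)}=p_{\cdot\nu a}$ and $\psi=\frac12p_{\cdot\nu\nu}$. Modulo $b$ and the $p_{\cdot ab}$, the remaining boundary conditions give $q^{(a)}_b+q^{(b)}_a\approx0$, $q^{(a)}_\nu\approx\psi_a$ and $\psi_\nu\approx0$. For $q=q^{(0)}-\psi$ it follows that
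\[
q(L)\approx0,\qquad q^{(I)}(L)\approx-q_I,\qquad q^{(0)}(L)\approx q_\nu .
\]
The second alternative now applies to $q$, and then to all the $q^{(a)}$. This proves the estimate for $p$.

\emph{2. Reduction to $r=0$.} The double trace of $W^\tT$ is zero, and that of $B\wedge a$ is $2\langle\Pi,a\rangle$. As $\Pi(dt,dt)\ne0$, subtracting a multiple of $dt\otimes dt$ from $a$ makes the double trace of $r$ zero. Then $r=\hat r^\tT$ for the Weyl tensor $\hat r$ with $\hat r_{abc\nu}=0$ and $\hat r_{\nu b\nu d}=-r^a{}_{bad}$. Extend $\hat r$ by a cutoff in $x$ and subtract it from $W$. These operations change $F$ and $\rho$ by $O(|\p r|+C_1|r|)$. We may thus assume $r=0$, and hence $\langle\Pi,a\rangle=0$.

\emph{3. The flux identity.} Let $Z$ be a unit vector near $e_0$ which is a constant combination of the $e_a$. In this step the index $0$ denotes contraction with $Z$. Let $\cT$ be the sum of the Maxwell stress tensors of the $2$-forms $W(\cdot,\cdot,Z,X)$, where $X$ runs over a constant orthonormal basis of $Z^\perp$. Then $\dv\cT=O(|W||F|+C_1|W|^2)$. The density $-\cT(\nabla t,Z)$ controls $|W(\cdot,\cdot,Z,\cdot)|^2$, and the energy gained through $\cC$ has density
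\[
\cT(\nu,Z)=W_{\nu b0c}W_0{}^b{}_0{}^c+W_{\nu b0\nu}W_0{}^b{}_{0\nu}.
\]
Write $C_{abc}=W_{abc\nu}$. From $W^\tT=-B\wedge a$ and the vanishing of the traces of $W$,
\begin{align*}
W_{0b0c}&=-(B_{00}a_{bc}+a_{00}B_{bc}-B_{0c}a_{0b}-B_{0b}a_{0c}),\\
W_{\nu b0\nu}&=W^c{}_{bc0}=-(\Pi_b^ca_{0c}+a^c_cB_{0b}-B_0^ca_{bc}).
\end{align*}
Also $W_{\nu b0c}=-C_{0cb}$ and $W_{0b0\nu}=C_{0b0}$. Define a vector field on $\cC$ by
\[
J^b=a_{00}\Pi^{bc}a_{0c}-\tfrac12Z^b\,\Pi^{cd}a_{0c}a_{0d}.
\]
Using $da=W_\nu+\rho$, $\langle\Pi,a\rangle=0$ and $\g^{bc}C_{0bc}=0$, we find, modulo $O(|a||\rho|+C_1|a|^2)$,
\[
\dv J=a_{00}B^{bc}C_{0bc}-\Pi^{bc}a_{0c}C_{0b0}.
\]
Subtract, and use the cyclic identity $C_{0cb}=C_{0bc}+C_{bc0}$. With the same error,
\begin{equation}\label{flux}
\cT(\nu,Z)-\dv J=\big(B_{00}a^{bc}-2B_0^ba_0^c\big)C_{0bc}-B_0^b\big(a_0^cC_{bc0}+a_b^cC_{c00}+a^c_cC_{0b0}\big).
\end{equation}
Write $a(Z,\cdot)=\sigma\,dt+\xi$ with $\xi(Z)=0$. Then
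\[
-J(dt)=\tfrac12Z(t)\big(-\sigma^2\,\Pi(dt,dt)+\Pi(\xi,\xi)\big),
\]
which controls $|a(Z,\cdot)|^2$ by (C). Now sum the energies $-\int_{S_t}\cT(\nabla t,Z)-\int_{\Si_t}J(dt)$ over a basis of $T\cC$ consisting of such $Z$. The result is equivalent to $\|(W,a)(t)\|^2$. Apart from the errors already listed, its change is the integral over $\cC_t$ of the right side of \eqref{flux}.

\emph{4. The remainder.} The trace of $W$ on $\cC$ is not controlled, so we must use the structure of \eqref{flux}. Let $\alpha$ be one of the $1$-forms $a(e_d,\cdot)$, and let $\Theta$ denote any $2$-form $W(\cdot,\cdot,X,X')$ with constant $X,X'$. The first group of terms in \eqref{flux} consists of multiples of $\alpha\wedge*\Theta$, pulled back to $\cC$. The second consists of multiples of components of $\alpha\wedge\Theta$. So each term has the form $\int_{\cC_t}\alpha\wedge\Omega$, where $\Omega$ is an $(n-1)$-form on the chart with
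\[
|\Omega|\le C_0|W|,\qquad |d\Omega|\le C_0|F|+C_1|W|.
\]
Let $\Theta_d=W(\cdot,\cdot,e_d,\nu)$ and extend $\alpha$ inward by $\hat\alpha=\alpha-\int_x^0\iota_{\p_x}\Theta_d\,dx'$. The $2$-form $d\hat\alpha-\Theta_d$ has no $dx$ component. Its $x$-derivative is therefore $-\iota_{\p_x}d\Theta_d$. At $x=0$ it is $O(|\rho|+C_1|a|)$, by the equation for $da$. Hence on each slice
\[
\|d\hat\alpha\|\le C_0\|(F,\rho)\|+C_1\|(W,a)\|.
\]
Cut $\hat\alpha$ off to $\{x>-\delta\}$. Its norm on a slice is then at most $C_0\delta^{1/2}\|(W,a)\|$. By Stokes' theorem on $M_t$,
\[
\Big|\int_{\cC_t}\alpha\wedge\Omega\Big|\le C_0\delta^{1/2}\big(\|(W,a)(t)\|^2+\|(W,a)(0)\|^2\big)+\delta^{-1}\int_0^t\|(W,a)\|\big(C_0\|(F,\rho)\|+C_1\|(W,a)\|\big).
\]
Fix $\delta$ small in terms of $C_0$, absorb the first term, and apply Gronwall's inequality.
\end{proof}

\section{Uniqueness and propagation of regularity}

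\begin{proposition}\label{unique}
Problem \eqref{IBVP} has at most one admissible solution with $g\in C^2$ and $\Rm_g\in C^1$.
\end{proposition}

\begin{proof}
Two solutions $g,g'$ have the same $2$-jet on $S$, and the same frame $e_a$ on $\cC$. The fields $\zeta(u-u',A-A')$ solve \eqref{lin} with $B=\frac12(A+A')$ and $r=0$. This $B$ satisfies (C), which is a convex condition. The terms $F,\rho,b$ are bounded pointwise by the differences of $g$, $u$ and $A$, and only those of $g$ and $A$ occur on $\cC$. Moreover $\|g-g'\|_{L^2(\Si_t)}\le C\|(g-g',p-p')(t)\|$, and $\p_t(g-g')=O(|g-g'|+|p-p'|)$. Sum the estimate of Theorem \ref{energy} over the charts and apply Gronwall's inequality.
\end{proof}

For $j\ge s_0$, we say that an admissible solution of \eqref{IBVP} on $[0,T]$ has \emph{level $j$} if $\cE_j\in L^\infty(0,T)$ and $p|_\cC\in H^j(\cC_T)$. For a nonzero tangential multi-index $\alpha$, the field
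\[
v=\zeta\p^\alpha(u,A)
\]
solves \eqref{lin} with $B=A$ and
\begin{equation}\label{src}
\begin{aligned}
F&=\zeta\p^\alpha\cF+[\cD,\zeta\p^\alpha]u,&\qquad r&=\zeta\p^\alpha\Rm_\g-\tfrac12\zeta\sum_{0<\beta<\alpha}\tbinom\alpha\beta\,\p^\beta A\wedge\p^{\alpha-\beta}A,\\
\rho&=\zeta\p^\alpha(\Gamma_\g*A)+[d,\zeta\p^\alpha]A,& b&=\zeta\p^\alpha(\mathring\nabla\g,2A,\vt).
\end{aligned}
\end{equation}
By \eqref{bulk}, any derivative of $u$ of order $j$ is a combination of tangential ones, with coefficients depending on $g$, plus a remainder. The remainder contains at most $j-1$ derivatives of $u$ and $j$ derivatives of $\vt$.

\begin{proposition}\label{apriori}
Let $g$ be a solution of level $s_0+1$ on $[0,T]$, $T\le1$.
\begin{enumerate}
\item There is $t_0>0$ such that $g$ is bounded at level $s_0$ and uniformly admissible on $[0,\min(T,t_0)]$. The time $t_0$ and the bounds depend only on the norm of order $s_0$ of the data and the initial admissibility constants.
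\item On all of $[0,T]$, $g$ is bounded at level $s_0$ in terms of these quantities, $\|g\|_{C^2(M_T)}$, and the admissibility constants on $[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem \ref{energy} with $|\alpha|=s_0$. We estimate lower order derivatives by integrating their time derivatives. The same is done for the remainders just mentioned, and for those which arise in passing from frame to coordinate components. These time derivatives obey the same bounds as the terms in \eqref{src}.

Let $y=\sup_{[0,t]}\cE_{s_0}$. By the product rule on slices, the space-time $L^2$ norms of $F,\rho,\p r,b$ are at most $C+t^{1/2}C(y)$. Here $C$ accounts for the top derivatives of $\g$ and $\vt$, and does not depend on $y$. Thus $y\le e^{tC(y)}(C+t^{1/2}C(y))$. Since $g$ and $A$ change by at most $tC(y)$ in $C^0$, (1) follows by continuity.

For $t\ge t_0$, Moser's inequalities hold on $M_t$ and $\cC_t$ with uniform constants. The $C^2$ norm of $g$ bounds $u,A,\p A,\vt,\p\vt$ pointwise. The quadratic part of $\p r$ consists of products of derivatives of two factors $\p A$, of total order at most $s_0-1$. Hence the same space-time norms are at most $C(1+\int_0^t\cE_{s_0}^2)^{1/2}$, and Gronwall's inequality gives (2).
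\end{proof}

The next result is not an a priori estimate: the higher regularity is part of the conclusion.

\begin{proposition}\label{prop}
Let $g$ be a solution of level $j$ on $[0,T]$, with compatible data of order $s$, where $s_0\le j\le s$.
\begin{enumerate}
\item If $j<s$, then $g$ has level $j+1$. The bound depends only on $T$, the bound at level $j$, the admissibility constants and the norm of the data.
\item If $j=s$, then $g\in\cX^s$. If a sequence of such solutions is bounded at level $s$ and uniformly admissible, and their data converge, then they converge in $\cX^s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the fields $v$ with $|\alpha|=j$, in all charts.

\emph{1. Initial values.} The equations can be solved for $\p_t(u,A)$. So $v$ is weakly continuous in $L^2$, and $v(0)$ is computed recursively from $(g,\p_tg)|_S$, $\g$ and $\vt$. By \eqref{compat}, the $t$-derivatives of order at most $s-1$ of the fields $(u,A)$ of $g_0$ obey the same recursion. If $j<s$, it follows that $v(0)$ is the corresponding derivative for $g_0$. Thus $v(0)\in H^1$, and by \eqref{compat} it satisfies the two algebraic boundary conditions in \eqref{lin} on $\Si$. Moreover $r(0),b(0)\in H^1(\Si)$. If $j=s$, then $v(0)$ and $r(0)$ lie in $L^2$ and depend continuously on the data.

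\emph{2. The sources.} Each of $F,\rho,\p r,b$ has the form
\begin{equation}\label{form}
\textstyle\sum c\,v+G
\end{equation}
with $c$ Lipschitz, the sum running over all the fields $v$. Indeed, the coefficients of the derivatives of order $j$ are functions of $g,u,\vt,\p\g$ and $\p A$, which are Lipschitz because $j\ge n/2+2$. The other products lie in $H^1$ by the product rule, except those containing a top derivative of $\g$ or $\vt$. The worst case occurs in $\p r$, where $m_1+m_2=j-1>1+(n-1)/2$. For $b$ we use $g|_\cC\in H^{j+1}$. So $G$ is bounded in $H^1$ in case (1), and stays in a compact subset of $L^2$ in case (2).

\emph{3. Extension to $t<0$.} Let $v^\circ=(p^\circ,W^\circ,a^\circ)\in H^1$ be supported in the chart, with $r^\circ=(W^\circ)^\tT+A(0)\wedge a^\circ$ and $\cB p^\circ$ in $H^1(\Si)$. Put
\[
\e^\circ=\textstyle\sum\big(\|v(0)-v^\circ\|+\|r(0)-r^\circ\|\big).
\]
In case (1) take $v^\circ=v(0)$, so that $\e^\circ=0$. In case (2) we can make $\e^\circ$ arbitrarily small with smooth $v^\circ$. To see this, let $a$ be the last component of $v$. The tensor $r(0)-A(0)\wedge a(0)$ has zero double trace, so it is the tangential part of an $L^2$ Weyl tensor on $\Si$. The boundary value of $W^\circ$ can be chosen near this tensor at an arbitrarily small cost in $L^2(S)$. For a convergent sequence of data, one $v^\circ$ serves for all late terms.

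For $t<0$ put $v=v^\circ$ and freeze the coefficients at $t=0$. The extended field solves \eqref{lin} in distributions, with right sides independent of $t$ for $t<0$. At $t=0$ the terms $F,\rho,\p_tr$ acquire Dirac masses of size $O(\e^\circ)$ in $L^2$. Here boundary values of $v$ are understood as tangential derivatives of traces of $H^1$ fields. That no other masses occur is seen by multiplying the equations of order $j-1$ by the Heaviside function and differentiating once.

Extend $G$ by reflection. Then \eqref{form} remains true up to these masses and an error in $L^\infty L^2$ supported in $t\le0$. For $b$ in case (1), extend $G$ instead by $G(0)\in H^1(\Si)$; by Step 1 there is then no error.

\emph{4. Mollification.} Let $P_\delta$ be a tangential mollifier of scale $\delta$, whose kernel is supported in $0<t<\delta$. Let $Q$ be any of the operators $\delta\p_aP_\delta$ and $P_{\delta'}-P_\delta$, $0<\delta'<\delta$. Define
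\[
\cK_\delta(w,t)=\inf_{w'}\big(\|w-w'\|_{L^2}+\delta\|w'\|_{H^1}\big),
\]
with norms over $(-1,t)\times S$ or $(-1,t)\times\Si$. Up to constants, this does not increase under changes of chart or multiplication by Lipschitz functions. For Lipschitz $c$ we have, in $L^2$ over the time interval $(0,t)$,
\begin{equation}\label{Fr}
\|Qw\|+\|[Q,c]\p_aw\|\le C\cK_\delta(w,t).
\end{equation}
Indeed, both operators are bounded on $L^2$, the second by Friedrichs' lemma \cite{Fr}, and both have norm $O(\delta)$ from $H^1$ to $L^2$.

The field $Qv$ is in $H^1$, since $\cD^\nu$ is constant and injective. It solves \eqref{lin} with right sides
\[
QF-[Q,\cD^a]\p_av,\qquad Qr-[Q,A]\wedge a,\qquad Q\rho-[Q,d]a,\qquad Qb .
\]
The terms \eqref{form} and the commutators are bounded by \eqref{Fr}. In $\p([Q,A]a)$ there is also the term $[Q,\p A]a$. It is $O(\delta)$ in $L^1L^2$, because $\p A$ is Lipschitz on each side of $t=0$. The errors supported in $t\le0$ contribute $O(\delta)$ in $L^1L^2$ and $O(\delta^{1/2})$ in $L^2L^2$. The Dirac masses contribute $O(\e^\circ)$ in $L^1L^2$. The initial terms in Theorem \ref{energy} involve only $v^\circ$ and $r^\circ$, and are $O(\delta)$.

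Let $y_\delta(t)$ be the supremum of $\|Qv(t')\|+\|Q\zeta\p^\alpha p\|_{L^2(\cC_{t'})}$ over $Q$, $v$ and $0\le t'\le t$. It is finite, and Theorem \ref{energy} gives
\[
y_\delta(t)\le C\big(\textstyle\sum\cK_\delta(v,t)+\cK_\delta(G,T)+\e^\circ\big)+C^\circ\delta^\kappa .
\]
Here $\kappa=1$ in case (1), $\kappa=\frac12$ in case (2), and only $C^\circ$ depends on $v^\circ$. Conversely, take $w'=P_\delta v$ in the definition of $\cK_\delta$, and compute $\p_xP_\delta v$ from the equation. This gives $\cK_\delta(v,t)\le C(\int_0^ty_\delta^2)^{1/2}+C\e^\circ+C^\circ\delta$. By Gronwall's inequality,
\begin{equation}\label{ydelta}
y_\delta(T)\le C\big(\cK_\delta(G,T)+\e^\circ\big)+C^\circ\delta^\kappa .
\end{equation}

\emph{5. Conclusion.} In case (1) the right side is $O(\delta)$. So $\p_aP_\delta v$ is bounded in $L^\infty L^2$, and its first component in $L^2(\cC_T)$. Let $\delta\to0$ and recover the normal derivatives from \eqref{bulk}.

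In case (2), \eqref{ydelta} shows that $P_\delta v\to v$ in $L^\infty L^2$, uniformly along the sequence. In particular $v\in C^0L^2$. For fixed $\delta$, the $P_\delta v$ are bounded in $L^\infty H^1$ and uniformly Lipschitz with values in $L^2$. Hence the $v$ are precompact in $C^0L^2$, and the solutions are precompact in $\cX^s$. Proposition \ref{unique} identifies the limit.
\end{proof}

\section{Construction of linearized solutions}

Fix a smooth admissible $g_0$ and a short interval $[0,T]$. In this section and the next, $\|\cdot\|_m$ is the $H^m$ norm on $M_T$ or $\cC_T$ of a tensor vanishing for $t\le0$. Such tensors may be regarded as defined on $[T-1,T]$, so the Sobolev and interpolation constants do not depend on $T$. We let $g$ be smooth, with $g-g_0$ vanishing for $t\le0$ and $\|g-g_0\|_{m_0}$ small. The integer $m_0=m_0(n)$ will be increased finitely many times.

\subsection{The boundary equations}
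Let $\beta=\dv-\frac12d\tr$. For a symmetric form $k$ put $Y=\beta k$. Then $E'(k)=Lk+\delta^*Y$, where $L+\frac12\Box$ has order zero. As in \cite{AA1}, we look for variations of the form
\[
h=k+\cL_Xg,\qquad h^\tT=k^\tT+2fA,
\]
where $f$ is a function on $\cC$ and $X$ is $f\nu$, extended by a cutoff in $x$. The Gauss equation gives the identity
\begin{equation}\label{Ham}
\cG(g):=H^2-|A|^2-R_{g_\cC}+(n-1)\lambda=2E(\nu,\nu)-\tr E .
\end{equation}
Put $w=k(\nu,\cdot)^\tT$, $\psi=\frac12(k_{\nu\nu}-\tr k^\tT)$ and $\eta=\psi+\e w_0$, with $\e>0$ small and fixed. Thus $k$ splits near $\cC$ into $w$ and $z=(k^\tT,\eta)$. Consider the system
\begin{equation}\label{model}
Lk=F\ \text{ in }M,\qquad k^\tT+2fA=r,\quad\eta=0,\quad Y_I=0,\quad Y_0=\e Y_\nu,\quad\cG'(h)=\sigma\ \text{ on }\cC .
\end{equation}
Write $\equiv$ for equality modulo given terms and terms of order zero in $(k,f)$. Using $k^\tT=r-2fA$, we have
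\[
Y_a\equiv\nu w_a+2\Pi_a^bD_bf-D_a\psi,\qquad Y_\nu\equiv\nu\psi+D^aw_a,\qquad (A'_h)_{ab}\equiv\tfrac12\nu k_{ab}-D_{(a}w_{b)}-D_aD_bf .
\]
Also $\cG'(h)\equiv2\langle\Pi,A'_h\rangle$. The last three conditions in \eqref{model} therefore read
\begin{equation}\label{bc}
\begin{aligned}
\nu w_I+\e e_Iw_0+2\Pi_I^bD_bf&\equiv0,\\
(1+\e^2)\nu w_0-\e\textstyle\sum e_Iw_I+2\e e_0w_0&\equiv\e\,\nu\eta-2\Pi_0^bD_bf,\\
\Pi^{ab}D_a(D_bf+w_b)&\equiv\tfrac12\Pi^{ab}\nu k_{ab}.
\end{aligned}
\end{equation}
We impose $Y_0=\e Y_\nu$, rather than $Y_0=0$, because this makes the left sides variational, apart from a damping term for $w_0$ and a term which the damping controls.

\subsection{Existence and tame estimates}

\begin{proposition}\label{linex}
For smooth $\mathbf f=(F,r,\sigma)$ vanishing for $t\le0$, the system \eqref{model} has a smooth solution vanishing for $t\le0$, and
\[
\|(k,f)\|_m\le C_m\big(\|\mathbf f\|_{m+m_0}+\|g-g_0\|_{m+m_0}\|\mathbf f\|_{m_0}\big).
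\]
\end{proposition}

\begin{proof}
After a bundle automorphism depending smoothly on the value of $g$, the splitting $k=(z,w)$ is independent of $t$. Choose a positive fibre metric equal to $|z|^2+(1+\e^2)w_0^2+\sum w_I^2$ near $\cC$, and a cutoff $\chi(x)$ equal to $1$ there. For $U=(k,f)$ and $\tilde U=(\tilde k,\tilde f)$ define the symmetric form
\begin{align*}
\mathfrak a(U,\tilde U)={}&\int_Mg^{\alpha\beta}\langle\mathring\nabla_\alpha k,\mathring\nabla_\beta\tilde k\rangle+2\int_\cC\Pi^{ab}\big(D_afD_b\tilde f+\tilde w_aD_bf+w_aD_b\tilde f\big)\\
&+\e\sum_I\int_M\chi\big(\nu\tilde w_I\,e_Iw_0-e_I\tilde w_I\,\nu w_0+\nu w_I\,e_I\tilde w_0-e_Iw_I\,\nu\tilde w_0\big).
\end{align*}
In the last line $(w_I)$ is differentiated with a metric connection. That line contributes no second order terms in the interior. Its boundary term is $\e\sum(\tilde w_Ie_Iw_0-\tilde w_0e_Iw_I)$. Consequently \eqref{model} is equivalent to $z|_\cC=(r-2fA,0)$ together with
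\begin{equation}\label{weak}
\mathfrak a(U,\tilde U)+2\e\int_\cC(e_0w_0)\tilde w_0=\int_M\langle F_1,\tilde k\rangle+\int_\cC\big(\langle F_2,\tilde w\rangle+F_3\tilde w_0+F_4\tilde f\big)
\end{equation}
for all test fields with $\tilde z|_\cC=0$. Apart from given terms, $F_1$ is of first order in $k$, $F_2$ is of order zero in $(k,f)$, and $F_3,F_4$ are of order zero in $(k,f,\p f,\nu z)$. We extend $F_2$ to $M$ using $\chi$.

\emph{Step 1.} Suppose that the $F_i$ are given and $z|_\cC=0$. We claim that \eqref{weak} has a smooth solution, with
\begin{equation}\label{princ}
|U(t)|_m^2\le C\big(\|F_1\|^2_{H^{m-1}(M_t)}+\|F_2\|^2_{H^m(M_t)}+\|(F_3,F_4)\|^2_{H^{m-1}(\cC_t)}\big).
\end{equation}
We use the variational method, as in \cite{DH}. Let $\mathcal H=L^2(S)\times L^2(\Si)$, and let $\mathcal V\subset H^1(S)\times H^1(\Si)$ be the subspace $z|_\Si=0$. Then
\[
\mathfrak a(U,\tilde U)=\int\big[-\mathfrak m(\p_tU,\p_t\tilde U)+\mathfrak p(\p_tU,\tilde U)+\mathfrak p(\p_t\tilde U,U)+\mathfrak q(U,\tilde U)\big]dt .
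\]
The form $\mathfrak p$ is bounded on $\mathcal H\times\mathcal V$. The symmetric form $\mathfrak m$ is bounded and coercive on $\mathcal H$, because $g(dt,dt)<0$ and $\Pi(dt,dt)<0$. The symmetric form $\mathfrak q$ is bounded on $\mathcal V$ and coercive modulo $\mathcal H$. For this we use that $\p_t$ is timelike, that $\e$ is small, the second half of (C), and the compactness of the trace $H^1(S)\to L^2(\Si)$.

Test with $\p_tU$. The top order $\mathfrak p$ terms cancel. The damping term controls $\|\p_tw_0\|_{L^2(\cC_t)}$, and so absorbs the $F_3$ term. Write the $F_2$ term as $\int\p_x\langle\chi F_2,\p_tw\rangle$, and integrate by parts in $t$ in the term containing $\p_x\p_tw$. Gronwall's inequality gives \eqref{princ} for $m=1$.

Next differentiate $j$ times in $t$ and test with $\p_t^{j+1}U$. Whenever the test field occupies a $\mathcal V$ slot of a commutator term, integrate by parts in $t$. Commutators with the damping term are absorbed like $F_3$. This bounds $\p_t^jU$ in $\mathcal V$ and $\p_t^{j+1}U$ in $\mathcal H$, for $j\le m-1$. These computations apply to Galerkin approximations, and so also give existence.

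The remaining derivatives follow by elliptic regularity on the slices, by descending induction on the number of $t$-derivatives. Here $k$ solves a coercive variational problem on $S$, and $f$ an elliptic equation on $\Si$. The coupling is of lower order: the $H^i$ estimate for $k$ requires $f\in H^{i-1/2}(\Si)$, and that for $f$ requires $k\in H^{i-1/2}(S)$. This proves the claim.

\emph{Step 2.} Given $U_i$, solve a Dirichlet wave problem with boundary value $(r-2f_iA,0)$. Cut the solution off by $\chi$, and regard it as a tensor with $w=0$. Obtain $U_{i+1}$ by adding to it the solution from Step 1 for which \eqref{weak} holds, with $F_1,\dots,F_4$ evaluated on $U_i$. Start from $U_0=0$, and put
\[
y_i(t)=\sup_{[0,t]}|U_i-U_{i-1}|_m^2,\qquad y_i^\p(t)=\|\nu(z_i-z_{i-1})\|^2_{H^{m-1}(\cC_t)}.
\]
By \eqref{princ} and \eqref{Dir}, the latter applied also to $\chi(z_{i+1}-z_i)$,
\[
y_{i+1}\le Cy^\p_i+C\int_0^ty_i,\qquad y^\p_{i+1}\le C\int_0^t(y_i+y_{i+1}).
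\]
Thus $y_{i+1}\le C\int_0^t(y_i+y_{i-1})$, and the iteration converges for every $m$.

Finally apply the same inequalities to the solution, keeping track of the coefficients. Those multiplying derivatives of top order involve a fixed number of derivatives of $g$. By Leibniz' rule, the other terms are bounded by $(1+\|g-g_0\|_{m_0+i})\sup|U|_{m-i}$ with $i\ge1$, or by similar expressions in $\mathbf f$. Gronwall's inequality, induction on $m$ and interpolation give the tame estimate.
\end{proof}

Suppose now that $\Phi(g):=(E(g),\,g_\cC-\g)$ vanishes to infinite order at $t=0$, and extend it by zero.

\begin{lemma}\label{newton}
There is a smooth $h$, vanishing for $t\le0$, such that
\[
\|h\|_m\le C_m\big(\|\Phi(g)\|_{m+m_0}+\|g-g_0\|_{m+m_0}\|\Phi(g)\|_{m_0}\big),\qquad\|\Phi(g)+\Phi'(g)h\|_0\le C\|\Phi(g)\|_{m_0}^2 .
\]
\end{lemma}

\begin{proof}
Solve \eqref{model} with $F=-E$, $r=\g-g_\cC$ and $\sigma=-\cG(g)$. The first estimate follows from Proposition \ref{linex} and \eqref{Ham}. Since $E'(\cL_Xg)=\cL_XE$,
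\[
\Phi(g)+\Phi'(g)h=(\delta^*Y+\cL_XE,\ 0).
\]
Call a term quadratic if it is bilinear in the $1$-jets of $E$ and of $(k,f)$. The Bianchi identity gives $\beta Lk=-\beta E=0$, and its linearization shows that $\beta E'(k)$ is quadratic. So $2\beta\delta^*Y=\Box Y+\Ric(Y)$ is quadratic. Linearizing \eqref{Ham} in the direction $h$ shows that $2\delta^*Y(\nu,\nu)-\dv Y$ is quadratic on $\cC$. Since $Y_I=0$ and $Y_0=\e Y_\nu$, this expression equals $(\nu+\e e_0)Y_\nu+O(Y)$. Thus $Y_I$ and $Y_0-\e Y_\nu$ satisfy Dirichlet conditions, and $Y_\nu$ a dissipative one. The energy estimate with multiplier $\p_t$ bounds $\|Y\|_1$ by the quadratic terms.
\end{proof}

\section{Nash-Moser iteration and proof of the main theorem}

\begin{proposition}\label{smooth}
For smooth admissible data, compatible to all orders, \eqref{IBVP} has a smooth solution on $[0,t_0]$, with $t_0$ as in Proposition \ref{apriori}.
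\end{proposition}

\begin{proof}
We first solve $\Phi(g)=0$ by Moser's scheme \cite{Mo}. Fix $m\ge m_0+2$, and then $N$ large. Let $S_\theta$ be smoothing operators with the usual bounds for Sobolev indices at most $N$. In the time variable we use a kernel supported in $t>0$ with $N$ vanishing moments. Then $S_\theta$ preserves vanishing for $t\le0$, and its bounds are independent of $T$.

Put $\theta_{i+1}=\theta_i^{3/2}$ and $g_{i+1}=g_i+S_{\theta_i}h_i$, where $h_i$ is given by Lemma \ref{newton} at $g_i$. We claim that $\|g_i-g_0\|_m$ stays small and that
\[
\|\Phi(g_i)\|_0\le\theta_i^{-1},\qquad\|g_i-g_0\|_N\le\theta_i^{3m}.
\]
If this holds at step $i$, then $\Phi(g_i)$ and $h_i$ are $O(\theta_i^{3m})$ in $H^{N-m}$, and $\|h_i\|_0\le C\|\Phi(g_i)\|_m$. For $N$ large, interpolation gives $\|\Phi(g_i)\|_m+\|h_i\|_m\le C\theta_i^{-4/5}$. Therefore
\[
\|g_{i+1}-g_0\|_N\le C\theta_i^{4m},\qquad\|\Phi(g_{i+1})\|_0\le C\theta_i^{-8/5}+C\|(1-S_{\theta_i})h_i\|_m\le C\big(\theta_i^{-8/5}+\theta_i^{5m-N}\big).
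\]
For $\theta_0$ large this closes the induction, and $\sum\theta_i^{-4/5}$ is small. The case $i=0$ holds once $T$ is small. The limit is an $H^m$ solution of $\Phi(g)=0$, with $g-g_0$ vanishing for $t\le0$.

Take $m$ large and apply Lemma \ref{gauge} with $\varphi_0=\mathrm{id}$. This gives a solution of \eqref{IBVP} of level $s_0$ on a short interval. It is smooth by Proposition \ref{prop}(1). Now suppose a smooth solution exists on $[0,T')$ with $T'\le t_0$. By Propositions \ref{apriori}(1) and \ref{prop}(1), it is uniformly admissible and bounded at every level. It thus extends smoothly to $t=T'$, where the construction can be restarted.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Approximate the data as in Lemma \ref{dense}. Since $s+1\ge s_0+3$, the approximations converge as data of order $s_0$. By Propositions \ref{smooth} and \ref{apriori}(1), their solutions exist on a common interval, and are uniformly admissible and bounded at level $s_0$. A subsequence converges in $C^2$ to a solution of \eqref{IBVP} of level $s_0$. By Proposition \ref{prop} this solution belongs to $\cX^s$, with the stated bound. Uniqueness is Proposition \ref{unique}.

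(2) This follows from (1) and Proposition \ref{prop}(2).

(3) By Propositions \ref{apriori}(2) and \ref{prop}, $g$ extends to an element of $\cX^s(M_{T'})$. It defines admissible compatible data of order $s$ at time $T'$, to which (1) applies. At $t=T'$ the two solutions have the same $t$-derivatives of $(u,A)$ of order less than $s$. Their union thus has level $s$, and so lies in $\cX^s$.

(4) Let $\varphi_0\in\cN^{s+1}$ be a formal solution of \eqref{wm} for the metric $g'$, with $\varphi_0=\mathrm{id}$ and $d\varphi_0(\nu_S')=\nu_S$ on $S$. Then $(\varphi_0)_*g'$ and $g$ have the same $(g_S,K,\nu_S,V|_S)$, and solve the same reduced equation formally. So $\varphi_0^*g-g'$ vanishes to order $s$ on $S$, and $(\varphi_0^*g)_\cC-\g$ vanishes to order $s-1$ on $\Si$.

We claim that $\varphi_0|_\cC=\mathrm{id}$ to order $s-1$. At first order this holds because the two corner angles agree, by Lemma \ref{corner}. Suppose it holds to order $j-1$, where $2\le j\le s-1$, and let $X=\p_t^j(\varphi_0-\mathrm{id})$ on $\Si$. The derivative $\p_t^{j-1}$ of $(\varphi_0^*g)_\cC-\g$ is twice the symmetric product of $dt$ and $g(X,\cdot)^\tT$. Hence $X=f\nu$. The derivative $\p_t^j$, restricted to $T\Si$, is then $2fA$. As $\tr_\Si A>0$, we get $f=0$, which proves the claim.

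Lemma \ref{gauge} now gives $\varphi$. The metric $\varphi_*g'$ is $C^2$, has $C^1$ curvature, solves \eqref{IBVP}, and is admissible near $S$. By Proposition \ref{unique} it equals $g$ there.
\end{proof}

\section{Concluding Remarks}

We now prove that the convexity assumption is sharp. Glancing instabilities of a similar kind were found for conformal boundary conditions in \cite{LRSW}.

\begin{proof}[Proof of Theorem \ref{ill}]
One of the following holds for some real covector $\xi_0$.
\begin{itemize}
\item[(a)] The polynomial $\tau\mapsto\Pi(\xi_0+\tau dt,\xi_0+\tau dt)$ has a root $\tau_0$ with $\mathrm{Im}\,\tau_0<0$.
\item[(b)] $\g(\xi_0,\xi_0)=\Pi(\xi_0,\xi_0)=0$, $|\Pi\xi_0|^2_\g>0$, and $c_0:=\Pi(\xi_0,dt)/\g(\xi_0,dt)<0$.
\end{itemize}
If $\Pi$ is not Lorentzian, it is negative definite on a plane containing $dt$, which gives (a). Otherwise the two cones cut $\{t=1\}$ in disjoint ellipsoids. Since $n\ge3$, these have a common tangent hyperplane which separates them. Its covector $\xi_0$ is null for both forms, and the separation gives $c_0<0$. The vectors $\xi_0^\sharp$ and $\Pi\xi_0$ span the two lines of contact, so they are not parallel. As $\Pi\xi_0$ is orthogonal to the null vector $\xi_0^\sharp$, it is spacelike. This gives (b).

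Define $\lambda$ by $H^2-|A|^2=-(n-1)\lambda$. For $g=dx^2+\g_x$, with $\g_x$ translation invariant, the Einstein equations are ODEs. They have an analytic solution on a short interval $[-\ell,0]$, with data $(\g,A)$ at $x=0$. Choose the torus so that the spatial part of $\xi_0$ lies in the dual lattice. For large integers $\mu$ put
\[
\xi=\mu(\xi_0+\tau dt)\ \text{ in case (a)},\qquad\xi=\mu\xi_0+\mu^{1/3}\tau\,dt\ \text{ in case (b)},
\]
with $\tau$ in a compact subset of the lower half plane. In the notation of \S5 with $\e=0$, take $f=e^{i\xi\cdot(t,y)}$ and $k=k(x)f$. The equation $Lk=0$ becomes
\begin{equation}\label{ode}
k''=\omega^2k+O(\mu)k+O(1)k',\qquad\omega(x)^2=\g_x(\xi,\xi),\quad\mathrm{Re}\,\omega>0 .
\end{equation}
In case (a), $\mathrm{Re}\,\omega\sim|\omega|\sim\mu$. In case (b), the analytic function $q(x)=\g_x(\xi_0,\xi_0)$ satisfies $q(0)=0$ and $q'(0)=-2A(\xi_0,\xi_0)=0$. So $|q'|\le C|q|^{1/2}$ if $\ell$ is small. Moreover $|\mathrm{Im}\,\omega^2|\sim\mu^{4/3}$ and $|\omega|^2\sim\mu^2|q|+\mu^{4/3}$. In both cases it follows that
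\[
\omega'=O(\mu),\qquad\mu/|\omega|=o(\mathrm{Re}\,\omega),\qquad\mathrm{Re}\,\omega\ge c\,|\mathrm{Im}\,\xi|.
\]
Hence $y_\pm=k'\pm\omega k$ satisfy $y_\pm'=\pm\omega y_\pm+o(\mathrm{Re}\,\omega)(|y_+|+|y_-|)$. Consider the solutions with $y_-(-\ell)=0$. They satisfy $|y_-|=o(|y_+|)$, and $|y_+|$ grows at rate at least $\frac12\mathrm{Re}\,\omega$. They are parametrized by $k(0)$, and $k'(0)=\omega(0)(1+o(1))k(0)$, with a matrix $o(1)$ holomorphic in $\tau$.

At $x=0$ impose $k^\tT=-2A$, $\psi=0$ and $Y^\tT=0$. By the formula for $Y_a$ in \S5.1, this determines $w=-2i\Pi\xi/\omega+o(\mu/|\omega|)$. The equation $\cG'(h)=0$, which is the last line of \eqref{bc}, becomes
\[
\Pi(\xi,\xi)-2\g(\Pi\xi,\Pi\xi)/\omega=o(\mu^2/|\omega|)+O(\mu).
\]
In case (a), divide by $\mu^2$; Rouch\'e's theorem gives a root near $\tau_0$. In case (b), divide by $\mu^{4/3}$. The limiting equation is
\[
c_0\Omega^3=2|\Pi\xi_0|_\g^2,\qquad\Omega^2=2\tau\g(\xi_0,dt),\quad\mathrm{Re}\,\Omega>0 .
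\]
Since $c_0<0$, it has roots with $\arg\Omega=\pm\pi/3$, and one of them has $\mathrm{Im}\,\tau<0$. Rouch\'e's theorem applies again.

The form $Y$ solves $\beta\delta^*Y=0$, which is an ODE of type \eqref{ode}. At $x=0$ we have $Y^\tT=0$, and $Y_\nu'=O(Y_\nu)$ by \eqref{Ham}. So the variables $y_\pm$ formed from $Y$ satisfy $|y_+|\le2|y_-|$ there. As $x$ decreases this inequality persists and $|y_-|$ increases. Thus $Y$ is controlled by its Cauchy data at $x=-\ell$, where $k$ is exponentially small.

It follows that each derivative of $E'(h)=\delta^*Y$, and of $h^\tT$ on $\{x=-\ell\}$, is $O(\mu^Ce^{(t-c)|\mathrm{Im}\,\xi|})$ for a fixed $c>0$. On $\{x=0\}$ we have $h^\tT=0$ and $|A'_h|\sim\mu^2e^{t|\mathrm{Im}\,\xi|}$. The Cauchy data of $h$ grow polynomially in $\mu$. Since $|\mathrm{Im}\,\xi|\ge c'\mu^{1/3}$, the real parts of $\exp(-\mu^{1/6})h$ have the required properties for $T<c$.
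\end{proof}

\begin{remark}\label{sign}
The construction uses only (a) or (b). Let $n=3$ and $\g=\mathrm{diag}(-1,1,1)$, and let $A$ have eigenvalues $-3,-6,2$ along the coordinate axes. Then $\lambda=0$ and $\Pi^{ab}=\mathrm{diag}(4,-1,-9)$, so $-\Pi$ satisfies (C). But (b) holds with $\xi_0=(\sqrt8,\sqrt5,\sqrt3)$. Hence the sign in (C) cannot simply be reversed. Both this example and the disjoint cones of Theorem \ref{ill} are allowed by the wording of $(*)$ in \cite{AA1}.
\end{remark}

\section{Appendix}

\begin{lemma}\label{dense}
Let $(g_0,\g,\vt)$ be compatible data of order $s\ge s_0+2$, and put $m=s+1$. There are smooth data $(g_0^i,\g^i,\vt^i)$, compatible to all orders, with $|(g^i_0-g_0)(0)|_m\to0$, $\g^i\to\g$ in $H^m(\cC)$ and $\vt^i\to\vt$ in $H^m(M)$.
\end{lemma}

\begin{proof}
We first approximate $(g_S,K)$ in $H^m\times H^{m-1}$ by smooth solutions of the constraints, following the scheme of Corvino and Schoen \cite{CS}. Put $\pi=K-(\tr K)g_S$, and consider the deformations
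\begin{equation}\label{conf}
\big(e^\phi g_S,\ \pi+\cL_Zg_S-(\dv Z)g_S\big),\qquad\phi,Z\in H^m\cap H^1_0 .
\end{equation}
The constraints become a semilinear system for $(\phi,Z)$ whose principal part is diagonal and of Laplace type. Its linearization is therefore Fredholm into $H^{m-2}$.

The full linearized constraint map is onto; this is also observed in \cite[\S7]{AA1}. Indeed, a pair $(N,X)$ annihilating its range solves the adjoint of the Dirichlet problem above. So it is $C^2$ up to the boundary and vanishes on $\Si$. Conformal variations which do not vanish on $\Si$ give $dN=0$ there. Interior variations give the equations for Killing initial data \cite{Mon}, which have the form
\[
\delta^*X=O(N),\qquad\nabla^2N=O(N,X,\nabla X).
\]
The first of these gives $\nabla X=0$ on $\Si$. Together they imply a linear ODE for $(N,dN,X,\nabla X)$ along every curve. Hence $(N,X)=0$.

We may thus add finitely many smooth directions to \eqref{conf} so that the linearization becomes surjective. Now replace $(g_S,\pi)$ by nearby smooth tensors. The implicit function theorem gives small deformations of this kind which solve the constraints. They are smooth by elliptic regularity.

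Next approximate $\nu_S$ and $\vt$ in $H^m$ by smooth fields. The gauge condition on $S$ and the reduced equation determine an infinite jet $g_0^i$. By the constraints and the Bianchi identity, it solves $E=0$ and $V=\vt^i$ to all orders. By \eqref{compat}, the jet of $g_0$ obeys the same recursion up to order $m$. So $|(g^i_0-g_0)(0)|_m\to0$.

In particular $\p_t^j(g_0^i)_\cC\to\p_t^j\g$ in $H^{m-j-1/2}(\Si)$ for $j<m$. By the trace theorem there are smooth $\g^i\to\g$ in $H^m(\cC)$ with these $t$-derivatives. The derivatives of order $j\ge m$ can be matched by a Borel series. Its $H^m$ norm can be made arbitrarily small, because $t^j\chi(t/\delta)\to0$ in $H^m$ as $\delta\to0$, for a cutoff $\chi$ and $j\ge m$.
\end{proof}

\end{document}
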